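\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator*{\med}{med}
\DeclareMathOperator{\rmed}{rmed}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\TV}{TV}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\hmu}{\hat\mu}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\bX}{\bm X}
\newcommand{\Pd}{P_n^{(2)}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\proofpart}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{\bf Affine equivariant location and scatter\\
with minimax bias in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
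The classical affine equivariant estimators of multivariate location and
scatter either break down under a small fraction of outliers or require a
combinatorial search. We show that at elliptical models this choice is not
forced. First we construct, from spatial signs of pairwise differences, a
deterministic affine equivariant estimator that runs in polynomial time and
attains any prescribed breakdown value below $1/2$. It needs polynomially many
observations and no moments, it is consistent for the shape of every elliptical
distribution, and its bias is bounded independently of the dimension. We then
show that at normal, Student and similar models, the maximum bias curve of
\emph{any} functional over total variation neighborhoods can be matched by an
affine equivariant polynomial-time estimator, up to an arbitrarily small fixed
shift in the contamination level. In particular this holds for the minimax bias
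itself, including its constant, at every contamination level below $1/2$.
\end{abstract}

\noindent{\it Keywords:} breakdown value, computational complexity, maximum
bias, spatial sign.

\section{Introduction}

A robust estimator of location and scatter in $p$ dimensions should be affine
equivariant, should resist many outliers with little bias, and should be
computable. The classical proposals meet only some of these demands.
M-estimators are found by simple iterations, but their breakdown value is at most
$1/(p+1)$ (Maronna, 1976). The minimum covariance determinant (Rousseeuw, 1985)
and S-estimators (Davies, 1987) withstand almost 50\% of outliers. Estimators
based on minimum distance, projections or depth have good bias properties as well
(Donoho and Liu, 1988; Maronna et al., 1992; Chen et al., 2018). However, the
known exact algorithms for these estimators take exponential time in $p$, and
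several of them are NP-hard on worst-case data (Bernholt, 2006). Zhu et al.\
(2022) point out that no efficiently computable affine equivariant estimator with
the highest breakdown value has been found.

A common response is to settle for orthogonal equivariance. The spatial sign
covariance matrix is the best known example. Raymaekers and Rousseeuw (2018)
embedded it in the class of generalized spatial sign covariance matrices (GSSCM),
which are fast, have a high breakdown value, and have the right eigenvectors at
elliptical distributions. But a GSSCM is not consistent for the shape matrix, and
its breakdown value protects only its eigenvalues. Its leading eigenvector can be
turned through a right angle by a fraction of outliers of order $1/p$, as we
recall in Section~\ref{sec:pca}.

Another line of work assumes a model for the clean data and asks for polynomial
running time. It began with Diakonikolas et al.\ (2016) and Lai et al.\ (2016),
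who treated a small fraction $\eps$ of outliers. For normal data the covariance
matrix can be estimated with error $O(\eps\log(1/\eps))$, and with error
$O(\eps)$ if outliers are only added (Diakonikolas et al., 2018). Novikov (2025)
obtained the former rate for elliptical distributions whose scatter matrix has
effective rank at least of order $\log p$, and Storozhenko (2026) treats
log-concave distributions. For large $\eps$, the mean of a distribution with
bounded covariance can be estimated up to $\eps=1/2$ (Hopkins et al., 2020; Zhu et
al., 2022; Chen et al., 2024). For normal data, bounded error in the covariance
at any level of contamination follows from the list decoding algorithm of Ivkov
and Kothari (2022); see also Diakonikolas et al.\ (2023). These results determine
the error up to constant or larger factors. At a given level such as $\eps=0.2$
they do not say whether efficient computation costs anything in bias.

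We show that it does not. Our main result, Theorem~\ref{thm:transfer}, starts
from an arbitrary location and scatter functional, which need be neither
equivariant nor computable. For every fixed $\eta>0$ it gives an affine
equivariant polynomial-time estimator whose error under a fraction $\eps$ of
outliers is at most the maximum bias of that functional at $\eps+\eta$,
simultaneously for all $\eps\le1/2-\eta$. To our knowledge this is new even at the
normal model. The construction needs a starting value, which is supplied by
Theorem~\ref{thm:fss}. That theorem gives an affine equivariant estimator with
breakdown value above $1/2-\eta$ at samples from \emph{every} elliptical
distribution, in time bounded by a polynomial whose degree does not depend on
$\eta$.

Several of our tools are borrowed. Downweighting along a polynomial with a large
second moment is the filter of Diakonikolas et al.\ (2016). Extracting a subspace
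of bounded dimension from moment tensors appears in Diakonikolas et al.\ (2017,
2021) and, for list decoding of a normal mean with known covariance, in Chen et
al.\ (2025). The search in Lemma~\ref{lem:slab} is modeled on the use of bands by
Diakonikolas et al.\ (2022). We also use an energy increment in the manner of
Frieze and Kannan (1999), the repeated median of Siegel (1982), and the frame
scaling algorithm of Dadush and Ramachandran (2024).

Section~\ref{sec:meth} defines the estimators and states the results.
Section~\ref{sec:pca} applies them to principal components, and
Section~\ref{sec:concl} discusses their limits. The proofs are deferred to the
Appendix.

\section{Methodology}\label{sec:meth}

\subsection{Setting}

Let $p\ge2$. We call $X$ elliptical with parameter $\theta=(\mu,\Sigma)$ if
$X=\mu+\Sigma^{1/2}Z$, where $\Sigma$ is positive definite, the law of $Z$ is
orthogonally invariant, and $P(Z=0)=0$. Neither moments nor a density are
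assumed. Let $\bX$ be an i.i.d.\ sample of size $n$. We write $\bX_m^*$ for any
dataset obtained by replacing at most $m$ of its points. The replacements may
depend on the sample.

For an estimate $(\hmu,\hS)$ let $\lambda_1\ge\dots\ge\lambda_p$ be the
eigenvalues of $\Sigma^{-1}\hS$. The usual losses for location, scatter and shape
are
\[
 \ell_1=\|\Sigma^{-1/2}(\hmu-\mu)\|,\qquad
 \ell_2=\max_j|\log\lambda_j|,\qquad
 \ell_3=\log(\lambda_1/\lambda_p).
\]
We also use the stronger shape distance
$\Delta(\hS,\Sigma)=\min_c(\sum_j(\log\lambda_j-c)^2)^{1/2}$, which satisfies
$\ell_3\le2\Delta$.

Running time counts arithmetic operations, square roots and comparisons of real
numbers, and a symmetric eigendecomposition is charged polynomial cost. Our
algorithms first express the data in the affine frame of the first $p+1$ affinely
independent observations, and they transform the result back at the end. This
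makes them exactly affine equivariant. Since the frame may consist of outliers,
the analysis has to cover arbitrarily ill-conditioned $\Sigma$ that depend on the
data. If there is no frame, or if a later step is undefined, we return the sample
mean and covariance. Sorting the observations beforehand by their classical
Mahalanobis distances gives permutation invariance whenever these distances are
distinct.

\subsection{Definition}

Fix $\eta\in(0,1/2)$. Let $\Sp$ be the sphere of radius $\sqrt p$ with uniform
distribution $\omega$, and let $u(y)=\sqrt p\,y/\|y\|$ be the spatial sign, with
$u(0)\in\Sp$ arbitrary. Let $\cP_k$ be the space of polynomials of degree at most
$k$ on $\Sp$, with the norm $\|\cdot\|$ of $L^2(\omega)$. We write $Q(f)$ for
$\int f\,dQ$. The repeated median of a function $f$ on a dataset
$x_1,\dots,x_n$ is
\[
 \rmed(f)=\med_i\,\med_{j\ne i}f(x_i-x_j).
\]

\begin{definition}
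Given weights $w_i\in[0,1]$ and an even function $\xi\ge0$, put
$\xi_i=\sum_{j\ne i}w_j\xi(x_i-x_j)$. \textbf{Downweighting by $\xi$} replaces
each $w_i$ by $w_i(1-\xi_i/\max\{\xi_j:w_j>0\})$.
\end{definition}

The idea is to choose $\xi$ so that it is large mainly on pairs that contain an
outlier. The outliers then lose almost as much weight as the clean points, so the
clean points keep their majority.

In the next definition $k$ is an absolute constant, and
$M_1,M_2,\delta_1,\delta_2$ depend only on $\eta$. They are chosen in the
Appendix.

\begin{definition}\label{def:fss}
Start with all $w_i=1$. In each round, let $Q$ be the distribution of the
differences $y=x_i-x_j$, $i\ne j$, with probabilities proportional to $w_iw_j$.
Carry out the following steps, starting a new round after any downweighting.
\begin{enumerate}
\item If $Q(y=0)>0$, downweight by $1_{\{y=0\}}$. Otherwise find either a proper
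subspace $E$ with $Q(E)>1/p$, and downweight by $1_E$, or a nonsingular matrix $A$
such that $u=u(Ay)$ satisfies $\|Q(uu^T)-I\|_F\le1/n$.
\item If $f=u^TDu$ has $Q$-variance above $M_1$ for some symmetric $D$ with
$\|D\|_F=1$, downweight by $(f-\rmed(f))^2$.
\item If $Q(f(u)^2)>M_2\|f\|^2$ for some $f\in\cP_k$, downweight by
$f(u)^2+f(-u)^2$.
\item Compute the unit vectors of Lemma~\ref{lem:slab} with $M=M_2$ and
$\delta=\delta_2$. If one of them, say $a$, has $\rmed(\ip ua^2)\le\delta_1$,
downweight by $1_{\{|\ip ua|>1/2\}}$.
\end{enumerate}
When a round ends without downweighting, the \textbf{filtered spatial sign} (FSS)
scatter matrix is $\hS=\rmed(\|Ay\|^2/p)\,(A^TA)^{-1}$.
\end{definition}

Step 1 is a weighted version of the symmetrized Tyler estimator of D\"umbgen
(1998). Steps 2 and 3 are eigenvalue problems. Step 4 looks for a hyperplane near
which the clean points are concentrated.

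\subsection{Location estimator}

Transform the data by the final $A$ and reset the weights to one. Record the
weighted mean, and downweight by $\ip vy^2$, where $v$ is a leading unit
eigenvector of the weighted covariance matrix. Repeat until this matrix vanishes
or no weight is left. Among the recorded means choose the $a$ that minimizes
\begin{equation}\label{eq:select}
 \max_{a'\ne a}\ \med_i\,\Big|\Big\langle\frac{a'-a}{\|a'-a\|},\,x_i-a\Big\rangle\Big| ,
\end{equation}
where $a'$ runs over the recorded means. The FSS location is $\hmu=A^{-1}a$.

\subsection{Robustness properties}

We begin with the breakdown value. Let $\kappa_-$ and $\kappa_+$ be the
$\eta^2/20$ and $1-\eta^2/20$ quantiles of $\|Z-Z'\|/\sqrt p$, where $Z'$ is an
independent copy of $Z$. Both are positive and finite.

\begin{theorem}\label{thm:fss}
There is an absolute constant $K$, and for each $\eta$ a constant $C$, with the
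following properties. The FSS estimator is affine equivariant and takes at most
$C(np)^K$ operations. For every elliptical distribution, $t\ge1$ and
$n\ge Cp^Kt$, with probability at least $1-e^{-t}$ its value at every $\bX_m^*$
with $m\le(1/2-\eta)n$ satisfies
\begin{gather}
 \Delta(\hS,\Sigma)\le C\Big(\sqrt{m/n}+\sqrt{p^Kt/n}\Big),\label{eq:shape}\\
 C^{-1}\kappa_-^2\,\Sigma\preceq\hS\preceq C\kappa_+^2\,\Sigma,\qquad
 \|\Sigma^{-1/2}(\hmu-\mu)\|\le C\kappa_+ .\label{eq:locscale}
\end{gather}
\end{theorem}

On this event the finite-sample replacement breakdown values of $\hmu$ and $\hS$
at $\bX$ exceed $1/2-\eta$. The proof also shows that nothing is downweighted in
Definition~\ref{def:fss} when $m=0$. On clean data the FSS shape therefore solves
D\"umbgen's estimating equation to within $1/n$.

A finer measure of robustness is the maximum bias curve, which is defined at a
given model. Let $P_\theta$ be the law of
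\begin{equation}\label{eq:model}
 X=\mu+s\,\Sigma^{1/2}g,\qquad g\sim N(0,I_p),
\end{equation}
where $s>0$ is independent of $g$ and has a fixed law $G$. We assume that either
$s\equiv1$ or $G$ has a density. This covers the normal, Student, Cauchy, slash
and Laplace models. A \emph{functional} $T$ is any map that assigns a vector and
a positive definite matrix to each distribution on $\R^p$. Its maximum bias over
total variation neighborhoods is
\[
 B_j(T,\eps)=\sup\{\ell_j(T(F),\theta):\ \TV(F,P_\theta)\le\eps\},
 \qquad j=1,2,3,
\]
where the supremum is over $F$ and $\theta$. The minimax bias in dimension $p$ is
$B^*_{j,p}(\eps)=\inf_TB_j(T,\eps)$. The following is our main result.

\begin{theorem}\label{thm:transfer}
For every $G$ as above and every $\eta\in(0,1/2)$ there are constants $K$ and $C$,
and in each dimension $p$ a list of at most $C$ distributions, such that the
following holds. For every functional $T$ on $\R^p$ there is a deterministic
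affine equivariant estimator that takes at most $C(np)^K$ operations, given the
table of values of $T$ on this list. If $\bX$ is sampled from any $P_\theta$,
$t\ge1$ and $n\ge Cp^Kt$, then with probability at least $1-e^{-t}$ its value at
every $\bX_m^*$ with $m\le(1/2-\eta)n$ satisfies
\[
 \ell_j\big((\hmu,\hS),\theta\big)\le B_j(T,\;m/n+\eta),\qquad j=1,2,3 .
\]
\end{theorem}

The list does not depend on $T$ or on the data. The estimator standardizes the
data by FSS and filters them once more. It then finds a subspace $V$ of bounded
dimension such that all planes orthogonal to $V$ show nearly the same picture,
jointly with $V$ and the radius. A coarse histogram of this picture selects a
distribution from the list, and the value of $T$ there yields the estimate. For
the minimax bias, one finite table serves all dimensions.

\begin{corollary}\label{cor:minimax}
Fix $G$, $\eta$, $j\in\{1,2,3\}$ and $\eps\le1/2-\eta$. There is a single
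deterministic polynomial-time algorithm that defines an affine equivariant
estimator in every dimension $p$ and, under the sampling conditions of
Theorem~\ref{thm:transfer}, satisfies
\[
 \ell_j\big((\hmu,\hS),\theta\big)\le B^*_{j,p}(\eps+\eta)+\eta
\]
at every $\bX_m^*$ with $m\le\eps n$, with probability at least $1-e^{-t}$.
\end{corollary}

Unlike in Theorem~\ref{thm:fss}, the exponent now depends on $\eta$. The
statistical query lower bounds of Diakonikolas et al.\ (2017) are evidence that
this cannot be avoided, even for a normal mean with known covariance.

\section{Application: principal component analysis}\label{sec:pca}

Consider $N(0,\Sigma)$ with $\Sigma=\mathrm{diag}(2,1,\dots,1)$ and known center.
Let $r$ be the median of $\|X\|$, so that $r^2\ge p-1$. Put a mass $\eps<1/2$ of
outliers at $re_p$, which leaves the median distance unchanged. The five radial
functions proposed by Raymaekers and Rousseeuw (2018) are bounded by one and equal
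one at that distance. The contaminated GSSCM is therefore diagonal, its first
$p-1$ entries are at most $2$, and its last entry is at least $\eps(p-1)$. As soon
as $\eps>2/(p-1)$, its leading eigenvector is orthogonal to the true one.

A bound on the shape loss prevents this. Let $\alpha_1>\alpha_2$ be the two
largest eigenvalues of $\Sigma$, and suppose that $\ell_3\le b$. After rescaling,
$\Sigma\preceq\hS\preceq e^b\Sigma$. The leading eigenpair $(\hat\alpha,\hat v)$
of $\hS$ then satisfies $\hat\alpha\ge\alpha_1$ and
$(\hat\alpha I-\Sigma)\hat v=(\hS-\Sigma)\hat v$. Taking norms gives
\[
 \sin\angle(\hat v,v_1)\le(e^b-1)\,\frac{\alpha_1}{\alpha_1-\alpha_2},
\]
where $v_1$ is the true leading eigenvector. By Theorem~\ref{thm:fss}, the
fraction of outliers that the first FSS component tolerates is bounded below in
terms of the relative eigengap alone, at every elliptical distribution and in
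every dimension. At the models \eqref{eq:model}, Corollary~\ref{cor:minimax}
allows $b=B^*_{3,p}(\eps+\eta)+\eta$.

\section{Conclusions}\label{sec:concl}

At elliptical models, affine equivariance and a breakdown value close to $1/2$ are
compatible with polynomial running time. At the models \eqref{eq:model} the same
is true of every attainable maximum bias curve, up to an arbitrarily small shift
in the contamination level.

These are theoretical results. The constants and the required sample sizes are
very large, and we do not propose the algorithms for practical use in their
present form. The guarantees hold for typical samples with arbitrary replacements,
and not for every dataset in general position, so they do not conflict with
worst-case hardness results. Theorem~\ref{thm:transfer} concerns total variation
neighborhoods and losses that are determined by one or two directions. We do not
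know whether it holds for the smaller neighborhoods of Huber's gross error model,
or for the Frobenius-type loss $\Delta$.

\begin{thebibliography}{99}\small
\bibitem{abr} Axler, S., Bourdon, P. and Ramey, W. (2001). \emph{Harmonic
Function Theory}, 2nd ed. Springer.
\bibitem{ber} Bernholt, T. (2006). Robust estimators are hard to compute.
Technical report, Universit\"at Dortmund.
\bibitem{css} Chen, H., Sridharan, D.N. and Steurer, D. (2024). Outlier-robust
mean estimation near the breakdown point via sum-of-squares. arXiv:2411.14305.
\bibitem{cgr} Chen, M., Gao, C. and Ren, Z. (2018). Robust covariance and scatter
matrix estimation under Huber's contamination model. \emph{Ann. Statist.} 46.
\bibitem{cckl} Chen, Z., Compton, S., Kane, D. and Li, J. (2025). High-accuracy
list-decodable mean estimation. arXiv:2511.17822.
\bibitem{dr} Dadush, D. and Ramachandran, A. (2024). Strongly polynomial frame
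scaling to high precision. arXiv:2402.04799.
\bibitem{dav} Davies, P.L. (1987). Asymptotic behaviour of S-estimates of
multivariate location parameters and dispersion matrices. \emph{Ann. Statist.} 15.
\bibitem{d16} Diakonikolas, I., Kamath, G., Kane, D., Li, J., Moitra, A. and
Stewart, A. (2016). Robust estimators in high dimensions without the computational
intractability. arXiv:1604.06443.
\bibitem{d17} Diakonikolas, I., Kane, D. and Stewart, A. (2017). Statistical query
lower bounds for robust estimation of high-dimensional Gaussians and Gaussian
mixtures. arXiv:1611.03473.
\bibitem{d18} Diakonikolas, I., Kamath, G., Kane, D., Li, J., Moitra, A. and
Stewart, A. (2018). Robustly learning a Gaussian: getting optimal error,
efficiently. arXiv:1704.03866.
\bibitem{d21} Diakonikolas, I., Kane, D., Kontonis, V., Tzamos, C. and Zarifis, N.
(2021). Agnostic proper learning of halfspaces under Gaussian marginals.
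arXiv:2102.05629.
\bibitem{d22} Diakonikolas, I., Kane, D., Kontonis, V., Tzamos, C. and Zarifis, N.
(2022). Learning general halfspaces with general Massart noise under the Gaussian
distribution. \emph{Proc. STOC}.
\bibitem{d23} Diakonikolas, I., Kane, D., Lee, J., Pensia, A. and Pittas, T.
(2023). A spectral algorithm for list-decodable covariance estimation in relative
Frobenius norm. arXiv:2305.00966.
\bibitem{dl} Donoho, D.L. and Liu, R.C. (1988). The ``automatic'' robustness of
minimum distance functionals. \emph{Ann. Statist.} 16.
\bibitem{dum} D\"umbgen, L. (1998). On Tyler's M-functional of scatter in high
dimension. \emph{Ann. Inst. Statist. Math.} 50.
\bibitem{fk} Frieze, A. and Kannan, R. (1999). Quick approximation to matrices and
applications. \emph{Combinatorica} 19.
\bibitem{hlz} Hopkins, S., Li, J. and Zhang, F. (2020). Robust and heavy-tailed
mean estimation made simple, via regret minimization. arXiv:2007.15839.
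\bibitem{ik} Ivkov, M. and Kothari, P. (2022). List-decodable covariance
estimation. \emph{Proc. STOC}.
\bibitem{lrv} Lai, K., Rao, A. and Vempala, S. (2016). Agnostic estimation of mean
and covariance. arXiv:1604.06968.
\bibitem{mar} Maronna, R.A. (1976). Robust M-estimators of multivariate location
and scatter. \emph{Ann. Statist.} 4.
\bibitem{msy} Maronna, R.A., Stahel, W.A. and Yohai, V.J. (1992). Bias-robust
estimators of multivariate scatter based on projections. \emph{J. Multivariate
Anal.} 42.
\bibitem{nov} Novikov, G. (2025). Nearly optimal robust covariance and scatter
matrix estimation beyond Gaussians. arXiv:2502.06564.
\bibitem{rr} Raymaekers, J. and Rousseeuw, P.J. (2018). A generalized spatial sign
covariance matrix. arXiv:1805.01417.
\bibitem{rou} Rousseeuw, P.J. (1985). Multivariate estimation with high breakdown
point. In \emph{Mathematical Statistics and Applications}, Vol.~B. Reidel.
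\bibitem{sie} Siegel, A.F. (1982). Robust regression using repeated medians.
\emph{Biometrika} 69.
\bibitem{sto} Storozhenko, A. (2026). On the SoS certifiability of log-concave
distributions. arXiv:2609.30105.
\bibitem{vw} van der Vaart, A.W. and Wellner, J.A. (1996). \emph{Weak Convergence
and Empirical Processes}. Springer.
\bibitem{zjs} Zhu, B., Jiao, J. and Steinhardt, J. (2022). Robust estimation via
generalized quasi-gradients. arXiv:2005.14073.
\end{thebibliography}

\appendix
\numberwithin{equation}{section}
\section{Appendix}

\subsection{Typical samples}\label{A:typ}

Let $\mathcal C_q$ be the class of sets described by a Boolean combination of at
most $q$ polynomial inequalities of degree at most $q$. In $\R^p$ or $\R^{p+1}$
its VC dimension is at most $C_qp^q$. Let $P_n$ be the empirical distribution of
the clean sample, and $\Pd$ that of its $n(n-1)$ differences. With probability at
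least $1-e^{-t}$, both differ from their expectations by at most
\[
 \gamma=C_q\sqrt{p^qt/n}
\]
on every set in $\mathcal C_q$. This is the VC bound (van der Vaart and Wellner,
1996) combined with the bounded differences inequality. It extends to $\Pd$ by
Hoeffding's representation of a U-statistic as an average of means of independent
terms. In Section~\ref{A:transfer} we apply it also to the pairs $(s_i,x_i)$ of
\eqref{eq:model}.

From now on we fix such a sample, with distinct points, and all arguments are
deterministic. Every function that we integrate has its level sets in
$\mathcal C_q$, where $q$ depends only on the degrees and the number of the
polynomials that define it. For functions involving a norm, note that the sign of
$\alpha+\beta\|z\|$ is determined by the signs of $\alpha$, $\beta$ and
$\alpha^2-\beta^2\|z\|^2$. If the function takes values in an interval of length
$b$, its empirical mean is thus within $b\gamma$ of its expectation. As
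$\mathcal C_q$ is affine invariant, this holds in all coordinate systems,
including those computed from contaminated data.

By enlarging $K$ and $C$ we may assume that $\eta n\ge2$ and $\gamma\le cp^{-q}$
for any prescribed constant $c$. We take $q\ge\max(k,2)$. Rotation invariance
gives
\begin{equation}\label{eq:sup}
 \sup_{\Sp}f^2\le(\dim\cP_k)\|f\|^2\le(p+1)^k\|f\|^2\qquad(f\in\cP_k).
\end{equation}

\subsection{Distributions on the sphere}

For a positive definite $R$ with $\tr R=p$, let $\nu_R$ be the law of
$u(R^{1/2}g)$. The constants in the next lemma do not depend on $p$.

\begin{lemma}\label{lem:acg}
\begin{enumerate}
\item[(a)] For each $\beta>0$ there is $c(\beta)>0$ such that for all $R$ and unit
$v$, the event $c(\beta)\,v^TRv\le\ip uv^2\le v^TRv/c(\beta)$ has
$\nu_R$-probability at least $1-\beta$.
\item[(b)] If $R\preceq aI$, and $D$ is symmetric with $\|D\|_F=1$, then
$\nu_R((u^TDu-\tr DR)^2)\le C(a)$.
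\item[(c)] If $\|R-I\|_F\le a$, then $\nu_R(f^2)\le C(a,k)\|f\|^2$ for
$f\in\cP_k$.
\item[(d)] If $I/a\preceq R\preceq aI$, then
$\Delta(R,I)\le2a^4\|\nu_R(uu^T)-I\|_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N=g^TRg/p$, so that $u=R^{1/2}g/\sqrt N$ and $EN=1$. We have
$Ee^{-\lambda N}\le(1+2\lambda)^{-1/2}$, and $\lambda=1/(2x)$ gives
$P(N\le x)\le\sqrt{ex}$. Since $\ip uv^2=(v^TRv)\,\zeta^2/N$ with $\zeta$ standard
normal, (a) follows.

If $R\preceq aI$, then $Ee^{-\lambda(N-1)}\le e^{\lambda^2a/p}$, so
$P(N<1/2)\le e^{-p/(16a)}$. In (b) and (c) the integrand is bounded by a fixed
power of $p$, using \eqref{eq:sup} for (c). It therefore suffices to integrate
over $N\ge1/2$.

For (b), let $b=\tr DR$, so $|b|\le\sqrt{ap}$. Then $u^TDu-b=g^THg/N$ with
$H=R^{1/2}(D-bI/p)R^{1/2}$. Here $\tr H=0$ and $\|H\|_F\le a(1+\sqrt a)$, and
$E(g^THg)^2=2\|H\|_F^2$.

For (c), split $f$ into its even and odd parts, which are orthogonal. We may then
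assume that $f$ is homogeneous of degree $l\le k$. On $N\ge1/2$ we have
$f(u)^2\le2^lh(R^{1/2}g)$ with $h=f^2$. The heat equation and Parseval's identity
for Hermite polynomials give
\[
 Eh(R^{1/2}g)=\sum_{j\le l}\frac{\ip{(R-I)^{\otimes j}}{E\nabla^{2j}h(g)}}{2^jj!},
 \qquad\|E\nabla^{2j}h(g)\|_F^2\le(2j)!\,Eh(g)^2 .
\]
Hence $Eh(R^{1/2}g)\le C(a,k)(Ef(g)^4)^{1/2}$. Gaussian hypercontractivity gives
$(Ef(g)^4)^{1/2}\le3^lEf(g)^2$. Finally
$Ef(g)^2=E(\|g\|^2/p)^l\,\|f\|^2\le(2l-1)!!\,\|f\|^2$.

For (d), assume that $R$ is proportional to $e^\Lambda$, with $\Lambda$ diagonal
and traceless. Then $\Delta=\|\Lambda\|_F$. Let
$z_j(t)=e^{t\Lambda_j}g_j^2/\sum_ie^{t\Lambda_i}g_i^2$ and
$\phi(t)=pE\sum_j\Lambda_jz_j(t)$. On $[0,1]$ we have $z_j(t)\ge a^{-2}z_j(0)$,
and $Ez_i(0)z_j(0)=1/(p(p+2))$ for $i\ne j$. So
\[
 \phi'(t)=p\sum_{i<j}Ez_i(t)z_j(t)\,(\Lambda_i-\Lambda_j)^2
 \ge\frac{p\,\Delta^2}{a^4(p+2)}\ge\frac{\Delta^2}{2a^4}.
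\]
Since $\phi(0)=0$ and $\phi(1)=\tr\Lambda(\nu_R(uu^T)-I)$, the Cauchy--Schwarz
inequality finishes the proof.
\end{proof}

Decompose $f\in\cP_k$ into spherical harmonics. On harmonics of degree $l$, the
$L^2(\omega)$ inner product is a constant multiple of the Frobenius inner product
of their traceless symmetric coefficient tensors (Axler et al., 2001, Chapter 5).
After rescaling we obtain a linear isometry $f\mapsto(F_0,\dots,F_k)$ that
commutes with orthogonal maps, where $F_l$ is a traceless symmetric tensor of
order $l$ and $F_0=\omega(f)$. Regard $F_l$ as a $p\times p^{l-1}$ matrix and
define
\[
 \Gamma(f)=\sum_{l=1}^kF_lF_l^T,\qquad\text{so that}\quad\tr\Gamma(f)\le\|f\|^2 .
\]

\begin{lemma}\label{lem:gamma}
\begin{enumerate}
\item[(a)] For orthogonal $O$ we have
$\|f\circ O-f\|^2\le k^2\tr\big((O-I)\Gamma(f)(O-I)^T\big)$.
\item[(b)] If $h\in\cP_k$ is a polynomial in $\ip uw$ for a unit vector $w$, then
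\[
 |\omega(fh)-\omega(f)\omega(h)|\le2^{k/2}\|h\|\,(w^T\Gamma(f)w)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Applying $O$ to one tensor index at a time gives
$\|O^{\otimes l}F_l-F_l\|_F\le l\,\|(O-I)F_l\|_F$, which proves (a).

In (b), the tensor $H_l$ of $h$ is zonal, so it is a multiple of the traceless
part of $w^{\otimes l}$. That part has norm at least $2^{-l/2}$. Indeed, for a
unit $w'\perp w$ the traceless tensor $\mathrm{Re}\,(w+iw')^{\otimes l}$ has norm
at most $2^{l/2}$ and has inner product one with $w^{\otimes l}$. Therefore
\[
 |\ip{F_l}{H_l}|\le2^{l/2}\|H_l\|_F\,|\ip{F_l}{w^{\otimes l}}|
 \le2^{k/2}\|H_l\|_F\,\|w^TF_l\| .
\]
Sum over $l\ge1$ and use the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:sandwich}
For every continuous $\varphi:\R^d\to[0,1]$ and $\delta>0$ there are polynomials
$\varphi^-\le\varphi\le\varphi^+$ on $\R^d$ such that
$\|(\varphi^+-\varphi^-)(u_1,\dots,u_d)\|\le\delta$ for all $p\ge d$.
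\end{lemma}

\begin{proof}
Let $\beta>0$. Fej\'er's theorem gives a trigonometric polynomial $\psi$ with
values in $[0,1]$ and $|\varphi-\psi|\le\beta$ on $\|z\|\le1/\beta$. Then
$|\varphi-\psi|\le\beta+\beta^2\|z\|^2$ everywhere. For even $l$, the Taylor
polynomial $\psi_l$ of degree $l-1$ satisfies
$|\psi-\psi_l|\le b\sum_v\ip vz^l/l!$, where $v$ runs over the frequencies of
$\psi$ and $b$ does not depend on $l$. Put
\[
 \varphi^\pm=\psi_l\pm\Big(\beta+\beta^2\|z\|^2+b\sum_v\ip vz^l/l!\Big).
\]
The even moments of linear forms under $\omega$ are at most those under
$N(0,I)$. So it suffices to take $\beta$ small and then $l$ large.
\end{proof}

\begin{lemma}\label{lem:slab}
There are absolute constants $k\ge2$ and $\rho\in(0,1/2)$ with the following
property. Let $Q$ be a finitely supported probability measure on $\Sp$ with
$Q(uu^T)\preceq2I$ and $Q(f^2)\le M\|f\|^2$ for all $f\in\cP_k$. For
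$\delta\in(0,1)$ one can compute at most $C(M,\delta)$ unit vectors such that
every unit $v$ with $Q(|\ip uv|\le\rho\delta)\ge1/5$ is within $2\delta$ of one of
them. The time is $C(M,\delta)$ times a fixed polynomial in $p$ and the support
size.
\end{lemma}

\begin{proof}
Under $\omega$ the density of $u_1$ is bounded uniformly in $p\ge3$, and for
$p=2$ it is integrable. So we can choose $\rho$ such that every interval of length
$8\rho$ has probability at most $1/20$, for all $p$. For each integer
$|j|\le12/\rho$, Lemma~\ref{lem:sandwich} gives a polynomial $h_j\ge0$ with
\[
 h_j(z)\ge1\ \text{ for }|z+j\rho|\le3\rho,\qquad
 \omega(h_j(u_1))\le1/10,\qquad\|h_j(u_1)\|\le2 .
\]
Let $k\ge2$ bound their degrees.

Suppose that $a\in\R^p$ and $t\ge\delta$ satisfy $\|v-a\|\le t$. We construct a
bounded number of vectors, one of which is within $(1-c)t$ of $v$, where
$c=c(M)\le\rho/10$ is positive. We include $a$ itself, so we may assume that
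$t'=\|v-a\|>(1-c)t$. Put $w=(v-a)/t'$.

Since $Q(|\ip uw|>10)\le0.02$, a set of mass at least $0.18$ satisfies both
$|\ip uv|\le\rho t$ and $|\ip uw|\le10$. On this set
$|\ip ua/t+\ip uw|\le2\rho$. It is therefore covered by the bands
$B_j=\{j\rho\le\ip ua/t<(j+1)\rho\}$ with $|j|\le12/\rho$, and on its intersection
with $B_j$ we have $h_j(\ip uw)\ge1$.

Let $f_j\in\cP_k$ represent the linear functional $f\mapsto Q(1_{B_j}f)$ on
$\cP_k$. Then $\omega(f_j)=Q(B_j)$ and $\|f_j\|^2\le MQ(B_j)$. By
Lemma~\ref{lem:gamma}(b),
\[
 0.18\le\sum_jQ\big(1_{B_j}h_j(\ip uw)\big)
 \le0.1+2^{k/2+1}\sum_j(w^T\Gamma(f_j)w)^{1/2}.
\]
Hence $\Gamma=\sum_j\Gamma(f_j)$ satisfies $w^T\Gamma w\ge c_0$ for an absolute
$c_0>0$, while $\tr\Gamma\le M$. An orthonormal eigenbasis of $\Gamma$ has at most
$2M/c_0$ members with eigenvalue at least $c_0/2$. One of these, say $e$,
satisfies $|\ip we|\ge c_1:=(c_0/(2M))^{1/2}$. We include $a\pm(c_1t/2)e$ for all
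these eigenvectors. For the right one and the right sign, the squared distance to
$v$ is at most
\[
 t'^2-c_1^2tt'+c_1^2t^2/4\le(1-c_1^2/4)\,t^2 .
\]
So $c=\min(\rho/10,c_1^2/8)$ works. The construction uses only $Q$, $a$ and $t$.

Start from $a=0$ and $t=1$, and apply the construction to all current vectors
until $t<\delta$. Then normalize the nonzero vectors obtained.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fss}}

Let $\cI$ index the points that were not replaced, so $|\cI|\ge(1/2+\eta)n$. Write
$w(\cI)=\sum_{i\in\cI}w_i$ and $W=\sum_iw_i$. In this section the constants depend
only on $\eta$.

\proofpart{Part 1: Equivariance and running time.}
Equivariance holds by the choice of frame. Each downweighting sets a positive
weight to zero, so there are at most $n+1$ rounds. Only Step 1 needs further
comment. If the differences in the support of $Q$ do not span $\R^p$, let $E$ be
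their span. Otherwise we use the following result of Dadush and Ramachandran
(2024).

\emph{Let $y_1,\dots,y_N$ span $\R^p$, let $c_j>0$ sum to $p$, and let $\beta>0$.
A deterministic algorithm with $\mathrm{poly}(N,p,\log(1/\beta))$ operations
returns either a set $S$ with $\sum_{j\in S}c_j>\mathrm{rank}\{y_j:j\in S\}$, or
positive numbers $z_j$ such that $v_j=\sqrt{z_j}Ay_j$, with
$A=(\sum_jz_jy_jy_j^T)^{-1/2}$, satisfy $\sum_j(\|v_j\|^2-c_j)^2\le\beta^2$.}

We take $c_j$ equal to $p$ times the probability of the $j$-th pair, and
$\beta=n^{-2}$. In the first case the span of $S$ is a proper subspace of mass
above $1/p$. In the second case $\sum_jv_jv_j^T=I$, so
$\|Q(uu^T)-I\|_F\le\sum_j|c_j-\|v_j\|^2|\le1/n$.

\proofpart{Part 2: Downweighting and the repeated median.}
For a given $\xi$ and index set $\mathcal J$, put
$S_{\mathcal J}=\sum w_iw_j\xi(x_i-x_j)$, summed over $i\ne j$ in $\mathcal J$,
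and let $S$ be the sum over all pairs. Downweighting removes a total weight
$S/\max\xi_j$. The weight removed from $\mathcal J$ exceeds that removed from
$\mathcal J^c$ by $(S_{\mathcal J}-S_{\mathcal J^c})/\max\xi_j$. So if
$S_{\mathcal J}\le\tau S$ in each of a sequence of downweightings, the total
weights $a$ and $a'$ removed from $\mathcal J$ and $\mathcal J^c$ satisfy
\begin{equation}\label{eq:major}
 a-a'\le\tau(a+a')\le\tau n .
\end{equation}

Next, for any interval $J$,
\begin{equation}\label{eq:rmed}
 \Pd(f\notin J)\le\eta^2/4\quad\Longrightarrow\quad\rmed(f)\in J .
\end{equation}
Indeed, at most $\eta n/2$ clean indices $i$ have more than $\eta n/2$ clean
partners $j$ with $f(x_i-x_j)\notin J$. For every other $i\in\cI$ the inner median
lies in $J$, and there are more than $n/2$ such $i$.

\proofpart{Part 3: The clean points keep their majority.}
Call a downweighting \emph{safe} if $\Pd(\xi)\le\eta^3Q(\xi)/4$. Let $Q_{\cI}$ be
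the part of $Q$ that comes from pairs in $\cI$. As long as
$w(\cI)-w(\cI^c)\ge\eta n$, we have
$w(\cI)(w(\cI)-1)\ge W^2/4\ge\eta^2n^2/4$, and therefore
\begin{equation}\label{eq:dom}
 Q_{\cI}(1)\ge1/4,\qquad Q_{\cI}\le4\eta^{-2}\Pd .
\end{equation}
A safe downweighting then has $S_{\cI}\le\eta S$. Initially
$w(\cI)-w(\cI^c)\ge2\eta n$, so by \eqref{eq:major} the inequality
$w(\cI)-w(\cI^c)\ge\eta n$ persists. By induction it suffices to show that each
downweighting is safe, assuming \eqref{eq:dom}.

\emph{Step 1.} We have $\Pd(y=0)=0$, and $\Pd(E)\le\gamma\le\eta^3/(4p)$ for every
proper subspace $E$. So both kinds of downweighting are safe.

Once $A$ is found, let $R$ be $A\Sigma A^T$ rescaled to trace $p$. For the
difference $y$ of two independent copies of $X$, the law of $u(Ay)$ is $\nu_R$.
Put $c=c(\eta^2/200)$ in Lemma~\ref{lem:acg}(a). For each unit $v$, the event of
that lemma fails on a set of $\Pd$-measure at most $\eta^2/100$. By \eqref{eq:dom}
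and \eqref{eq:rmed},
\begin{equation}\label{eq:dir}
\begin{gathered}
 Q\big(c\,v^TRv\le\ip uv^2\le v^TRv/c\big)\ge\tfrac14-\tfrac1{25}>\tfrac15,\\
 c\,v^TRv\le\rmed(\ip uv^2)\le v^TRv/c .
\end{gathered}
\end{equation}
As $Q(uu^T)\preceq2I$, the first line gives $R\preceq(10/c)I$.

\emph{Step 2.} Let $f=u^TDu$ and $b=\tr DR$. Lemma~\ref{lem:acg}(b) gives
$\Pd((f-b)^2)\le C_1$. Markov's inequality and \eqref{eq:rmed} give
$|\rmed(f)-b|\le2\sqrt{C_1}/\eta$. Hence $\Pd(\xi)\le C_2$ for
$\xi=(f-\rmed(f))^2$, whereas $Q(\xi)$ is at least the variance of $f$. So the
step is safe with $M_1=4C_2/\eta^3$.

If Step 2 does not downweight, then integrating
$(b-Q(f))^2\le2(f-Q(f))^2+2(f-b)^2$ against $Q_{\cI}$ gives
$(b-Q(f))^2/4\le2M_1+8C_1/\eta^2$ for every $D$. Since $|Q(f)-\tr D|\le1/n$, we
conclude that
\begin{equation}\label{eq:frob}
 \|R-I\|_F\le C_3 .
\end{equation}

\emph{Step 3.} By \eqref{eq:frob}, Lemma~\ref{lem:acg}(c) and \eqref{eq:sup}, we
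have $\Pd(f(u)^2)\le C_4\|f\|^2$. Both $Q$ and $\Pd$ are symmetric, so the step is
safe with $M_2=4C_4/\eta^3$.

\emph{Step 4.} For a unit $a$ we have $Q(\ip ua^2)\ge3/4$ and
$Q(\ip ua^4)\le M_1+4$. The Cauchy--Schwarz inequality gives
$Q(|\ip ua|>1/2)\ge1/(4(M_1+4))$. Put $\beta=\eta^3/(32(M_1+4))$ and
$\delta_1=c\,c(\beta)/4$. If $\rmed(\ip ua^2)\le\delta_1$, then
$a^TRa\le c(\beta)/4$ by \eqref{eq:dir}. Lemma~\ref{lem:acg}(a) now gives
$\Pd(|\ip ua|>1/2)\le2\beta$, so this step is safe too.

In particular the weights never run out, and the algorithm ends with a matrix $A$.

\proofpart{Part 4: The shape.}
Choose $\delta_2\in(0,1)$ with $4\delta_2^2(10/c)\le c\delta_1/4$. In the last
round, let $\lambda$ be the smallest eigenvalue of $R$, with unit eigenvector $v$.
Suppose that $\lambda\le\min(c\rho^2\delta_2^2,\,c\delta_1/4)$. By \eqref{eq:dir}
and Lemma~\ref{lem:slab}, some vector $a$ of Step 4 is within $2\delta_2$ of $v$.
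Then
\[
 (a^TRa)^{1/2}\le\sqrt\lambda+2\delta_2\sqrt{10/c}\le\sqrt{c\delta_1},
\]
so $\rmed(\ip ua^2)\le\delta_1$, and the round was not the last. This
contradiction shows that $I/C\preceq R\preceq CI$.

By \eqref{eq:major} with $\tau=\eta<1/2$, the weight removed from $\cI$ is at most
three times that removed from $\cI^c$, hence at most $3m$. In particular nothing
is removed when $m=0$. Let $f=u^TDu$ with $\tr D=0$ and $\|D\|_F=1$. Then
$|Q(f)|\le1/n$ and $Q(f^2)\le M_1+1$, and $\Pd(f^2)\le C$ by \eqref{eq:frob}.

Compare $\Pd$ with the measure that gives mass $w_iw_j/(n(n-1))$ to each observed
difference. The latter is a multiple of $Q$, by a factor at most one. It arises
from $\Pd$ by removing a mass of at most $8m/n$ and adding a mass of at most
$2m/n$. Applying the Cauchy--Schwarz inequality to both pieces gives
$|\Pd(f)|\le C\sqrt{m/n}+1/n$. Since $|f|\le p$ and $\nu_R(uu^T)-I$ is traceless,
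\[
 \|\nu_R(uu^T)-I\|_F\le C\sqrt{m/n}+1/n+2p\gamma .
\]
Now \eqref{eq:shape} follows from Lemma~\ref{lem:acg}(d), because
$\Delta(\hS,\Sigma)=\Delta(R,I)$.

\proofpart{Part 5: Scale and location.}
Use the coordinates $Ax$, in which $\Sigma$ has condition number at most $C$. By
\eqref{eq:rmed}, $\rmed(\|y\|^2/p)$ lies between
$\kappa_-^2\lambda_{\min}(\Sigma)$ and $\kappa_+^2\lambda_{\max}(\Sigma)$. This
gives the first half of \eqref{eq:locscale}.

Given $Z$, we have $\|Z-Z'\|\ge\|Z\|$ with probability at least $1/2$. Hence
$P(\|Z\|>\sqrt p\,\kappa_+)\le\eta^2/10$. The set $\mathcal J$ of indices
$i\in\cI$ with $\|Z_i\|\le\sqrt p\,\kappa_+$ therefore has at least
$(1+\eta)n/2$ elements. For every unit $v$,
\begin{equation}\label{eq:second}
 \frac1n\sum_{i\in\mathcal J}\ip v{x_i-\mu}^2
 \le\varsigma^2:=2\kappa_+^2\lambda_{\max}(\Sigma).
\end{equation}
So $S_{\mathcal J}\le2n^2\varsigma^2$ throughout the location algorithm.

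Consider the first time at which $S\le(2/\eta)S_{\mathcal J}$. It exists because
the algorithm ends with $S=0$. At that time $w(\mathcal J)\ge\eta n/2$ by
\eqref{eq:major}. Let $a^*$ be the weighted mean then. We have
$S=2W\sum_iw_i\ip v{x_i-a^*}^2$ for a leading eigenvector $v$, so
\[
 \sum_iw_i\ip{v'}{x_i-a^*}^2\le4n\varsigma^2/\eta^2
\]
for every unit $v'$. Restricting this sum to $\mathcal J$ and using
\eqref{eq:second} gives $\|a^*-\mu\|\le C\varsigma$.

By \eqref{eq:second}, for each unit $v$ more than half of the observations satisfy
$|\ip v{x_i-\mu}|\le2\varsigma/\sqrt\eta$. Hence for every $a$ the median of
$|\ip v{x_i-a}|$ is within $2\varsigma/\sqrt\eta$ of $|\ip v{\mu-a}|$. The
criterion \eqref{eq:select} is thus at most $C\varsigma$ at $a^*$, and so also at
its minimizer $a$. Taking $a'=a^*$ shows that $\|a-a^*\|\le C'\varsigma$. This
proves the second half of \eqref{eq:locscale}. \qed

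\subsection{Proof of Theorem \ref{thm:transfer}}\label{A:transfer}

Put $\tau=\eta/18$ and $\eps=m/n$. Constants may now depend on $G$ and $\eta$. The
degree $k$ below is a new constant, unrelated to that of Definition~\ref{def:fss}.
The constants are chosen in the order
\[
 C_0;\quad M,b,M_3;\quad d_0;\quad\Phi_d,p_0;\quad J;\quad k;\quad\zeta;\quad q,\gamma .
\]

Under \eqref{eq:model} the quantiles $\kappa_\pm$ are bounded away from zero and
infinity, uniformly in $p$. Standardize the data by the FSS estimates. By
Theorem~\ref{thm:fss}, the true parameter in the new coordinates satisfies
\begin{equation}\label{eq:local}
 \|\mu\|\le C_0,\quad\Sigma=\sigma^2R,\quad\tr R=p,\quad
 C_0^{-1}\le\sigma\le C_0,\quad R\succeq I/C_0,\quad\|R-I\|_F\le C_0 .
\end{equation}
The losses are affine invariant, so we stay in these coordinates. Write
$r=\|x\|/\sqrt p$ and $u=u(x)$, so that $x=ru$. Parts 1--5 assume $p\ge p_0$. The
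remaining dimensions are treated in Part 6.

\proofpart{Part 1: Filtering.}
Choose a compact interval in $(0,\infty)$ that contains $s$ with probability at
least $1-\tau$. For $s$ in this interval, \eqref{eq:local} bounds the
Kullback--Leibler divergence of $N(\mu,s^2\Sigma)$ from $N(0,s^2\sigma^2I)$ by a
constant. The positive part of the log density ratio has expectation at most this
constant plus one. So there is an $M$ such that the ratio exceeds $M$ with
probability at most $\tau$. Choose $b$ with $P(r>b)\le\tau$.

Let $\mathcal E$ be the event that $s$ lies in the interval, the ratio is at most
$M$, and $0<r\le b$. It is described by a bounded number of quadratic inequalities
in $(s,x)$, and $P(\mathcal E)\ge1-3\tau$. On $\mathcal E$ the law of $X$ is at
most $MP_0$, where $P_0$ is the spherical law of $\sigma sg$. Put
\[
 M_3=(M/\tau+1)/\tau,\qquad d_0=\lceil4M_3/\tau^2\rceil .
\]
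Note that $d_0$ does not depend on $J$ or $k$.

Divide $(0,b]$ into $J$ equal intervals, with right endpoints $r_j$. Cell $j$
consists of the $x$ whose radius $r$ is in the $j$-th interval. Let $\pi_j$ be its
$P_0$-probability. Let $\lambda_j$ be the fraction of the observations in cell $j$
plus $1/J$, so that $\sum_j\lambda_j\le2$. Let $\mathcal H$ be the Hilbert space
of tuples $f=(f_1,\dots,f_J)\in\cP_k^J$ with
\[
 \|f\|_{\mathcal H}^2=\sum_j\lambda_j\|f_j\|^2 ,
\]
and put $f(x)=f_j(u)$ for $x$ in cell $j$.

Give weight one to the observations in the cells and weight zero to the others.
Let $Q=n^{-1}\sum_iw_i\delta_{x_i}$. While some $f\in\mathcal H$ has
$Q(f^2)>M_3\|f\|_{\mathcal H}^2$, multiply each $w_i$ by
$1-f(x_i)^2/\max\{f(x_l)^2:w_l>0\}$. After at most $n$ steps,
\begin{equation}\label{eq:filtered}
 Q(f^2)\le M_3\|f\|_{\mathcal H}^2\qquad(f\in\mathcal H).
\end{equation}

Little clean weight is lost. The cells with $\pi_j>\lambda_j/\tau$ contain at most
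$\tau n$ observations. Let $\mathcal J$ index the unreplaced observations that
satisfy $\mathcal E$ and lie in the other cells. Take $\gamma(p+1)^k\le1/J$. Under
$P_0$ the sign is uniform and independent of the radius, so by \eqref{eq:sup},
\[
 \frac1n\sum_{i\in\mathcal J}f(x_i)^2
 \le\sum_{j:\,\pi_j\le\lambda_j/\tau}(M\pi_j+1/J)\|f_j\|^2
 \le\tau M_3\|f\|_{\mathcal H}^2 .
\]
Thus at most a fraction $\tau$ of the weight removed in each step comes from
$\mathcal J$. With $\gamma\le\tau$ we obtain, for every $\varphi$ with values in
$[0,1]$,
\begin{equation}\label{eq:onesided}
 P_n(\varphi)\le Q(\varphi)+\eps+6\tau .
\end{equation}

\proofpart{Part 2: The subspace $V$.}
Let $h\in\mathcal H$ represent the functional $f\mapsto Q(f)$. By
\eqref{eq:filtered}, $\|h\|_{\mathcal H}^2\le M_3$. For a subspace $V$, let
$\Pi_V$ be the orthogonal projection of $\mathcal H$ onto the tuples of
polynomials of degree at most $k$ in the projection of $u$ on $V$. Put
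$e(V)=\|\Pi_Vh\|_{\mathcal H}^2$. We claim that one can compute a $V$ with
$\dim V\le d_0$ and
\begin{equation}\label{eq:regular}
 e(V+W)-e(V)\le\tau^2\qquad\text{for every plane }W\perp V .
\end{equation}

Put $\Gamma=\sum_j\lambda_j\Gamma(h_j)$, so $\tr\Gamma\le M_3$, and let $\zeta>0$
be small. Given a current $V$, let $U$ be spanned by $V$ and the eigenvectors of
$\Gamma$ with eigenvalue above $\zeta$. Let $U'$ be $U$ with two further
dimensions added, or all of $\R^p$ if there is no room. Then
$\dim U'\le\dim V+M_3/\zeta+2$. So there is a set of planes in $U'\cap V^\perp$,
of size bounded in terms of $\dim V$, $M_3$ and $\zeta$, such that every plane in
$U'\cap V^\perp$ is carried to one of them by an orthogonal map $O$ that fixes $V$
pointwise and has $\|O-I\|_{\rm op}\le\zeta$.

An arbitrary plane $W\perp V$ is carried into $U'\cap V^\perp$ by at most two
reflections whose normals are orthogonal to $U$. By Lemma~\ref{lem:gamma}(a), each
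such reflection moves $h$ by at most $2k\sqrt\zeta$, and the map $O$ moves it by
at most $k\zeta\sqrt{M_3}$. So some plane $W'$ of the finite set satisfies
\[
 \big|\sqrt{e(V+W)}-\sqrt{e(V+W')}\big|\le4k\sqrt\zeta+k\zeta\sqrt{M_3}.
\]
For small $\zeta$ this implies $|e(V+W)-e(V+W')|\le\tau^2/2$.

Start from $V=\{0\}$. While some plane of the finite set increases $e$ by more
than $\tau^2/2$, add it to $V$. Since $0\le e\le M_3$, this happens at most
$2M_3/\tau^2$ times, and the final $V$ satisfies the claim.

Put $d=\dim V+2$ and fix an orthonormal basis of $V$. From now on $W$ denotes an
orthonormal pair orthogonal to $V$, and $x_W\in\R^d$ denotes the coordinates of
$x$ along the basis of $V$ followed by this pair. The algorithm picks one such
pair $W_0$.

\proofpart{Part 3: A finite family of test functions.}
Suppose that $G$ has a density. The law of $(\sigma s,X_W)$ on $\R^{1+d}$ is that
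of
\[
 (\sigma s,\ \mu_W+s\Sigma_W^{1/2}g),
\]
where $\theta_W=(\mu_W,\Sigma_W)$ is the marginal parameter. Call this law
$P^*_\vartheta$, with $\vartheta=(\sigma,\theta_W)$. In the normal case we omit
the first coordinate, here and in the test functions below. By \eqref{eq:local},
$\vartheta$ lies in a compact set $\Theta_d$ of nondegenerate parameters that does
not depend on $p$. The map $\vartheta\mapsto P^*_\vartheta$ is continuous in total
variation, because the law of $\sigma s$ is, and so is the normal conditional law
of $X_W$ given $\sigma s$. The densities of the $P^*_\vartheta$ therefore form a
compact subset of $L^1$.

Let $\psi_1,\dots,\psi_N$ be the products of tent functions on a fine grid in a
large cube, and let $\psi_0=1-\sum_{c\ge1}\psi_c$. For $c\ge1$ let $H_c$ be the
distribution with density proportional to $\psi_c$, and let $H_0=H_1$. The maps
$f\mapsto\sum_c(\int f\psi_c)H_c$ are contractions of $L^1$. As the grid becomes
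finer and the cube grows, they converge to the identity on continuous functions of
compact support, hence uniformly on compact subsets of $L^1$. We can thus fix the
grid so that
\begin{equation}\label{eq:hist}
 \TV\Big(P^*_\vartheta,\ \sum_cP^*_\vartheta(\psi_c)H_c\Big)\le\tau
 \qquad(\vartheta\in\Theta_d).
\end{equation}
Let $\Phi_d$ be the set of all sums of distinct $\psi_c$. Over all $d\le d_0+2$
this gives finitely many Lipschitz, piecewise polynomial functions with values in
$[0,1]$. For $\varphi\in\Phi_d$ write $\varphi_W(x)=\varphi(r,x_W)$.

By \eqref{eq:local}, $r-\sigma s\to0$ in probability as $p\to\infty$, uniformly in
the parameter. We choose $p_0\ge d_0+4$ such that for $p\ge p_0$,
\begin{equation}\label{eq:radius}
 |P^*_\vartheta(\varphi)-P_\theta(\varphi_W)|\le\tau\qquad(\varphi\in\Phi_d).
\end{equation}

\proofpart{Part 4: All planes look alike.}
We show that $J$ and $k$ can be chosen so that
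\begin{equation}\label{eq:alike}
 |Q(\varphi_W)-Q(\varphi_{W_0})|\le8\tau\qquad\text{for all }W
 \text{ and all }\varphi\in\Phi_d .
\end{equation}
On cell $j$ replace $\varphi_W(x)=\varphi(r,ru_W)$ by $\varphi(r_j,r_ju_W)$. By
\eqref{eq:filtered}, $Q(\|u_W\|^2)\le2M_3d$. So the replacement changes the
integral by at most $\mathrm{Lip}(\varphi)\,(b/J)(1+\sqrt{2M_3d})$. Choose $J$ to
make this at most $\tau$.

Apply Lemma~\ref{lem:sandwich} with $\delta=\tau/\sqrt{2M_3}$ to each of the
finitely many functions $z\mapsto\varphi(r_j,r_jz)$, and let $k\ge1$ bound all the
degrees. Evaluating the polynomials at $u_W$ gives $f_W^\pm\in\mathcal H$ with
$\|f_W^+\|_{\mathcal H}\le2$ and, by \eqref{eq:filtered},
$Q(f_W^+-f_W^-)\le\tau$. Hence $|Q(\varphi_W)-Q(f_W^+)|\le2\tau$.

As $f_W^+$ lies in the range of $\Pi_{V+W}$, we have
$Q(f_W^+)=\ip{\Pi_{V+W}h}{f_W^+}_{\mathcal H}$. By \eqref{eq:regular} this is
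within $2\tau$ of $\ip{\Pi_Vh}{f_W^+}_{\mathcal H}$. The last number does not
depend on $W$, because $\Pi_Vh$ is invariant under the orthogonal maps that fix
$V$ pointwise. This proves \eqref{eq:alike}.

\proofpart{Part 5: The estimate.}
Combining \eqref{eq:radius}, the sampling error $\gamma\le\tau$,
\eqref{eq:onesided} and \eqref{eq:alike}, we find that for every $W$, with
$\vartheta=(\sigma,\theta_W)$,
\[
 P^*_\vartheta(\varphi)\le Q(\varphi_{W_0})+\eps+16\tau\qquad(\varphi\in\Phi_d).
\]
The algorithm computes the numbers $Q((\psi_c)_{W_0})$, whose sum is at most one.
It rounds them down to multiples of $1/\lceil(N+1)/\tau\rceil$ and adds the
missing mass to the entry $c=0$. The result is a probability vector $z$, taken
from a finite set that does not depend on $p$. Let $\varphi$ be the sum of those
$\psi_c$ for which $P^*_\vartheta(\psi_c)>z_c$. The last display then gives
$\sum_c(P^*_\vartheta(\psi_c)-z_c)_+\le\eps+17\tau$. By \eqref{eq:hist}, the
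distribution $F^*_{d,z}=\sum_cz_cH_c$ satisfies
\begin{equation}\label{eq:feasible}
 \TV(P^*_\vartheta,F^*_{d,z})\le\eps+\eta\qquad\text{for every }W .
\end{equation}

Consider the Markov kernel that maps $(\varrho,y)\in\R^{1+d}$ to
$(y,\varrho g')\in\R^p$, where $g'\sim N(0,I_{p-d})$. It carries $P^*_\vartheta$
to the member $P_{\theta'}$ of the model with
$\theta'=((\mu_W,0),\,\Sigma_W\oplus\sigma^2I)$. In the normal case we use
$\varrho=1$ and obtain $\Sigma_W\oplus I$ instead. Let $F_{d,z}$ be the image of
$F^*_{d,z}$. These distributions form the list in the theorem.

A Markov kernel does not increase total variation. So \eqref{eq:feasible} gives
\[
 \ell_j(T(F_{d,z}),\theta')\le B_j:=B_j(T,\eps+\eta).
\]
The losses have the directional forms
\begin{gather*}
 \ell_1=\max_v\frac{|v^T(\hmu-\mu)|}{\sqrt{v^T\Sigma v}},\qquad
 \ell_2=\max_v\Big|\log\frac{v^T\hS v}{v^T\Sigma v}\Big|,\\
 \ell_3=\max_{v,v'}\Big(\log\frac{v^T\hS v}{v^T\Sigma v}
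   -\log\frac{v'^T\hS v'}{v'^T\Sigma v'}\Big),
\end{gather*}
so they do not increase when we pass to marginals. Let $(a,S)$ be the marginal of
$T(F_{d,z})$ on the first $d$ coordinates. Then
\begin{equation}\label{eq:allW}
 \ell_j((a,S),\theta_W)\le B_j\qquad\text{for every }W .
\end{equation}

An orthogonal transformation of the pair $W$ gives another admissible pair. So
\eqref{eq:allW} remains true when $(a,S)$ is transformed by an orthogonal map of
the last two coordinates. For fixed $\theta_W$, the estimates with loss at most
$B_j$ form a convex set. For $\ell_3$ this is because the condition reads
$c\,\Sigma_W\preceq S\preceq ce^{B_3}\Sigma_W$ for some $c>0$. Hence
\eqref{eq:allW} also holds for the average of $(a,S)$ over these maps, which has
the form $((a_V,0),\,S_V\oplus\alpha I_2)$.

The algorithm returns $\hmu=a_V\in V$ and $\hS=S_V\oplus\alpha I_{V^\perp}$,
transformed back to the original coordinates. For every $W$, the marginal of this
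estimate on $V+W$ is the average just formed. Any two directions $v,v'$ lie in
$V+W$ for some $W$. By the directional forms,
$\ell_j((\hmu,\hS),\theta)\le B_j$.

\proofpart{Part 6: Small dimensions and running time.}
If $p<p_0$, let $Q$ be the empirical distribution of the standardized data. Take
$d=p$ and $P^*_\vartheta=P_\theta$, without a radial coordinate, and construct the
$\psi_c$ as in Part 3. Then $P_\theta(\varphi)\le Q(\varphi)+\eps+\gamma$ for
$\varphi\in\Phi_p$. The rounding of Part 5 gives \eqref{eq:feasible}, and we
return $T(F^*_{p,z})$.

All steps consist of FSS, linear algebra in dimension at most $J(p+1)^k$, searches
through sets of bounded size, and one table lookup. The running time is therefore
polynomial. Affine equivariance again holds by the choice of frame. \qed

\subsection{Proof of Corollary \ref{cor:minimax}}

For each of the finitely many pairs $(d,z)$, let
\[
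 \mathcal F_{d,z}=\{\vartheta\in\Theta_d:\ \TV(P^*_\vartheta,F^*_{d,z})\le\eps+\eta\}.
\]
This set does not depend on $p\ge p_0$. As table entry choose a $d$-dimensional
estimate $(a,S)$ whose largest loss $\ell_j$ over $\mathcal F_{d,z}$ is within
$\eta$ of the infimum. The choice is arbitrary if the set is empty.

For every $p\ge p_0$ and every functional $T$ on $\R^p$, the kernel argument of
Part 5 shows that the marginal of $T(F_{d,z})$ has loss at most $B_j(T,\eps+\eta)$
on all of $\mathcal F_{d,z}$. The chosen entry therefore has loss at most
$B^*_{j,p}(\eps+\eta)+\eta$ there. By \eqref{eq:feasible}, all marginal parameters
of the true distribution lie in $\mathcal F_{d,z}$ when $m\le\eps n$. So
\eqref{eq:allW} holds with this bound, and the rest of Part 5 is unchanged. The
finitely many dimensions $p<p_0$ are treated in the same way. The resulting table
is finite and is part of the algorithm. \qed

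\end{document}
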